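\documentclass[11pt,reqno]{amsart}
\usepackage{amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\newtheorem{exas}[equation]{Examples}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ev}{ev}

\title{Acyclicity in type $\mathrm{II}_1$ through small stabilizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

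\begin{abstract}
De la Harpe and McDuff proved that the unitary group of a properly infinite von Neumann algebra is acyclic. We show that in type $\mathrm{II}_1$ the answer depends on the factor. Using a stabilization by sparse matrices of summable rank, we prove that the algebraic $K$-groups of von Neumann's continuous ring over any field vanish in all positive degrees, and that its group of units is acyclic. The same holds for the ring of operators affiliated with an ultrapower $R^\omega$ of the hyperfinite factor, and the unitary group of $R^\omega$ is acyclic as well. In contrast, for every free group factor $M$, the Schur multiplier of the unitary group and the algebraic $K$-group $K_2(M)$ have infinite rank.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Bbbk$ be a field. The normalized rank defines a metric on the union of the matrix algebras
\[
\Bbbk\subset M_2\Bbbk\subset M_4\Bbbk\subset\cdots
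\]
under the diagonal embeddings. The completion $\cM_\Bbbk$ is von Neumann's continuous ring (\cite{vn}). It is the basic example of a \emph{continuous factor}, the algebraic counterpart of a factor of type $\mathrm{II}_1$. Every $\mathrm{II}_1$ factor $M$ gives another example, namely the ring $\cU(M)$ of operators affiliated with $M$. We write $U(M)$ for the unitary group of $M$. All groups in this article are discrete, and a group is \emph{acyclic} if its integral homology vanishes in positive degrees.

For infinite operator algebras, higher homology and higher algebraic $K$-theory are well understood. De la Harpe and McDuff proved that the unitary and the invertible elements of a properly infinite von Neumann algebra form acyclic groups (\cite{hm}). Algebraic and topological $K$-theory agree for stable $C^*$-algebras (\cite{sw}) and for properly infinite ones (\cite{cp}). These results need room for infinitely many orthogonal copies of a given projection, and a finite trace leaves no such room.

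In type $\mathrm{II}_1$ the picture is known in degree one. The group $U(M)$ is perfect (\cite{broise}), the Fuglede--Kadison determinant detects $K_1(M)$ (\cite{fh}, \cite{lr}), and $K_1(\cU(M))=0$ (\cite{lr}, \cite[Chapter 9]{luck}). Unit groups of continuous factors are perfect too (\cite{bs}). This leaves the problem of whether the theorem of de la Harpe and McDuff extends to type $\mathrm{II}_1$, that is, whether the vanishing continues in higher degrees. We know of no earlier result on it in any degree $\ge 2$, for any $\mathrm{II}_1$ factor or continuous factor. We show that both answers occur.

Let $R$ be the hyperfinite $\mathrm{II}_1$ factor, and $R^\omega$ its ultrapower along a free ultrafilter on $\N$. The following is Theorem \ref{thm:vanish}.

\begin{thm}\label{intro:vanish}
\item[i)] Let $A$ be $\cM_\Bbbk$, for any field $\Bbbk$, or $\cU(R^\omega)$. Then $K_n(A)=0$ for all $n\ge 1$, and the group of units $A^\times$ is acyclic.
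\item[ii)] The group $U(R^\omega)$ is acyclic.
\end{thm}

Next let $L\F_m$ be the von Neumann algebra of the free group on $m$ generators. We prove (see Theorem \ref{thm:free})

\begin{thm}\label{intro:free}
Let $2\le m\le\infty$ and $M=L\F_m$. Then the image of the composite
\[
H_2(U(M),\Z)\to K_2(M)\to K_2(\cU(M))
\]
has infinite rank. In particular, neither $U(M)$ nor $\cU(M)^\times$ is acyclic.
\end{thm}

Thus $H_2(U(M),\Z)$ and $K_2(\cU(M))$ are nonconstant invariants of $\mathrm{II}_1$ factors, unlike their analogues in degree one. Our methods do not decide whether the unitary group of $R$ itself is acyclic, and they do not compute $K_n(R^\omega)$ for $n\ge2$.

Part i) of Theorem \ref{intro:vanish} rests on an idea of Abadie and Corti\~nas (\cite{ac}), which refines a telescoping argument of \cite[Lemma 3.26]{cmr}. They observed that telescoping over infinitely many small errors does not require the compact operators. It can be carried out in the ring $I_S$ spanned by the matrices $\diag(\alpha)U_f$, where $f$ is a partial injection of $\N$ and $\alpha$ lies in a symmetric ideal $S$ of sequences. They measure smallness by a norm, and obtain homotopy invariance for the stabilized theory. We measure it by the rank. The stabilization is then small enough to fit back inside matrices over the original ring, so no $K$-theory is lost in passing to it. Put
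\[
S(A)=\{\alpha\in A^\N:\textstyle\sum_j(\rk\alpha_j)^p<\infty\text{ for all }p>0\},\qquad Q(A)=A^\N/S(A).
\]
We obtain the following result (Theorem \ref{thm:descent}), which reduces exact statements about $A$ to approximate ones.

\begin{thm}\label{intro:descent}
Let $A$ be a continuous factor and $n\ge1$. If $K_n(Q(A))$ and $K_{n+1}(Q(A))$ vanish, then so does $K_n(A)$.
\end{thm}

To verify the hypothesis we average tensor powers, and apply the theorem of Varadarajan and Berrick that binate groups are acyclic (\cite{var}, \cite{ber}). The averaging is an approximate form of Fell's absorption principle, which was used in \cite{aas} to trivialize flat bundles in topological $K$-theory. The commuting conjugates it requires are in the spirit of \cite{bip}.

Theorem \ref{intro:free} is proved by a different method. A $2$-cycle defines a bilinear form on spaces of matrix representations, as in Goldman's work \cite{gol}, and this form vanishes if the cycle bounds. Since the elements of a free group factor have only approximate matrix models, we need a quantitative form of this statement. We get it from a B\'ezout estimate of the kind used by Yomdin (\cite{yc}). For earlier uses of Jacobians of relations to bound the size of microstate spaces, see \cite{hjk} and its references.

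The plan of the article is this. Section \ref{sec:prelis} collects standard facts. In Section \ref{sec:stab} we construct the small stabilization of a continuous factor and prove Theorem \ref{intro:descent}. Section \ref{sec:binate} shows that certain asymptotic groups of units are binate. In Section \ref{sec:hh} we produce Hochschild chains over $\cU(L\F_m)$ which are far from being boundaries. The two main theorems are deduced in Section \ref{sec:K}.

\section{Preliminaries}\label{sec:prelis}

\subsection{Continuous factors}
A \emph{rank function} on a von Neumann regular ring $A$ is a map $\rk:A\to[0,1]$ which is positive on nonzero elements, is additive on orthogonal idempotents, and satisfies $\rk 1=1$ and $\rk(ab)\le\min(\rk a,\rk b)$. It is subadditive, so $\rk(a-b)$ is a metric. A \emph{continuous factor} is a simple, non-artinian regular ring which is complete for such a metric. We use the following facts; see \cite{good}, especially Chapter 19.

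The rank extends to matrices over $A$, with $\rk(1_m)=m$. After normalizing it, $M_mA$ is again a continuous factor. If $e,f\in M_mA$ are idempotents and $\rk e\le\rk f$, then $e$ is equivalent to an idempotent of $f(M_mA)f$. The ring $A$ is unit-regular, and so has stable rank one. If $M$ is a $\mathrm{II}_1$ factor with trace $\tau$, then $\cU(M)$ is a continuous factor, the rank of an operator being the trace of its support. Moreover $M_m\cU(M)=\cU(M_mM)$, and $M$ is dense in $\cU(M)$ for the rank metric.

\begin{lem}\label{lem:units}
Let $A$ be a unit-regular ring with a rank function, and $a,b\in A$. There is $g\in A^\times$ with $\rk(a-g)\le\rk(1-ab)$.
\end{lem}
\begin{proof}
Write $a=eg$ with $e$ idempotent and $g$ a unit. Then
\[
\rk(g-a)=1-\rk e\le 1-\rk(ab)\le\rk(1-ab).\qedhere
\]
\end{proof}

\subsection{Rings with local units}\label{subsec:local}
A ring $B$ has \emph{local units} if each finite subset lies in $eBe$ for some idempotent $e\in B$. Every two-sided ideal of a regular ring has local units. For such $B$, the group $K_n(B)$ is the filtered colimit of the groups $K_n(eBe)$, and $B$ satisfies excision in $K$-theory (\cite{sus}). Thus if $B$ is an ideal of a unital ring $B'$, there is an exact sequence
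\begin{equation}\label{seq:exc}
K_{n+1}(B'/B)\to K_n(B)\to K_n(B')\to K_n(B'/B).
\end{equation}
Two further properties follow by comparing the induced functors on projective modules over the corners. First, if two homomorphisms between rings with local units have orthogonal images, then their sum induces the sum of the induced maps. Second, if $V,W\in B'$ and $WV=1$, then $x\mapsto VxW$ induces the identity of $K_n(B)$.

\subsection{Binate groups}
A group $G$ is \emph{binate} if for every finitely generated subgroup $H$ there are a homomorphism $\psi:H\to G$, whose image commutes with $H$, and an element $u\in G$, such that
\begin{equation}\label{eq:binate}
h\psi(h)=u\psi(h)u^{-1}\qquad(h\in H).
\end{equation}
Binate groups are acyclic (\cite{var}, \cite{ber}).

\section{The ring $I_{S(A)}$}\label{sec:stab}

Throughout this section $A$ is a continuous factor. Let $\ell^{0+}=\bigcap_{p>0}\ell^p$, so that $S(A)$ consists of the sequences whose ranks lie in $\ell^{0+}$. It is a two-sided ideal of the regular ring $A^\N$, and therefore has local units.

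For an injection $f$ from a subset of $\N$ to $\N$, let $U_f$ be the $\N\times\N$ matrix with ones in the positions $(f(j),j)$ and zeros elsewhere. Following \cite{ac}, we put
\begin{align*}
\Gamma^\infty(A)&=\operatorname{span}_\Z\{\diag(\alpha)U_f:\alpha\in A^\N\},\\
I=I_{S(A)}&=\operatorname{span}_\Z\{\diag(\alpha)U_f:\alpha\in S(A)\},
\end{align*}
where $f$ ranges over all partial injections. Moving $U_f$ past a diagonal matrix reindexes the sequence and replaces some of its terms by zero. This preserves $S(A)$. Hence $\Gamma^\infty(A)$ is a ring, $I$ is an ideal of it, and $I$ has local units of the form $\diag(e)$ with $e=e^2\in S(A)$. Each $X\in I$ has a bounded number of nonzero entries in each row and column, and satisfies $\sum_{i,j}\rk X_{ij}<\infty$. Let
\[
\iota:A\to I,\qquad\iota(a)=aE_{11}.
\]

\begin{prop}\label{prop:stable}
The map $\iota_*:K_n(A)\to K_n(I)$ is injective.
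\end{prop}
\begin{proof}
Suppose $\iota_*x=0$. Then $x$ already vanishes in $K_n(I_e)$, where $I_e=\diag(e)I\diag(e)$ for some idempotent $e\in S(A)$ with $e_1=1$. Choose an integer $m\ge\sum_j\rk e_j$. By comparison of idempotents we can choose, one after another, orthogonal idempotents $f_j\in M_mA$ with $f_j$ equivalent to $e_j$ and $f_1=E_{11}$. Thus there are columns $x_j\in A^{m\times1}$ and rows $y_j\in A^{1\times m}$ with
\[
y_ix_j=\delta_{ij}e_j,
\]
where $x_1$ and $y_1$ are the first standard basis vectors. Define
\[
\phi:I_e\to M_mA,\qquad\phi(X)=\sum_{i,j}x_iX_{ij}y_j .
\]
The ranks of the terms are summable and $M_mA$ is complete, so the series converges unconditionally. The same is true of the series $\sum_{i,j,l}x_iX_{ij}Y_{jl}y_l$, which equals both $\phi(XY)$ and $\phi(X)\phi(Y)$. Hence $\phi$ is a ring homomorphism. The composite $\phi\iota$ is the corner inclusion $A\to M_mA$, which induces an isomorphism on $K_n$. Therefore $x=0$.
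\end{proof}

Let $\sigma:A^\N\to A^\N$ be the shift, $\sigma(\alpha)_j=\alpha_{j+1}$, and let $\ev_1(\alpha)=\alpha_1$. Note that $\sigma$ preserves $S(A)$.

\begin{lem}\label{lem:telescope}
As maps $K_n(S(A))\to K_n(I)$, we have
\[
\iota_*(\ev_1)_*=\diag_*(1-\sigma_*).
\]
\end{lem}
\begin{proof}
Let $s(j)=j+1$, and let $U_s^t$ be the transpose of $U_s$. Then $U_s^tU_s=1$ and
\[
\diag(\alpha)=\iota(\alpha_1)+U_s\diag(\sigma\alpha)U_s^t .
\]
The two summands are homomorphisms with orthogonal images. Now apply the two properties recalled in \S\ref{subsec:local}.
\end{proof}

\begin{thm}\label{thm:descent}
Let $n\ge1$. If $K_n(Q(A))=K_{n+1}(Q(A))=0$, then $K_n(A)=0$.
\end{thm}
\begin{proof}
By \eqref{seq:exc}, the map $K_n(S(A))\to K_n(A^\N)$ is bijective. Let $\Delta:A\to A^\N$ be the inclusion of the constant sequences. Given $x\in K_n(A)$, let $y\in K_n(S(A))$ be the unique preimage of $\Delta_*x$. Since $\sigma\Delta=\Delta$, uniqueness gives $\sigma_*y=y$. Since $\ev_1\Delta$ is the identity, $(\ev_1)_*y=x$. Lemma \ref{lem:telescope} now gives $\iota_*x=0$, and Proposition \ref{prop:stable} gives $x=0$.
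\end{proof}

\section{Binate groups of units}\label{sec:binate}

\begin{defi}\label{defi:rep}
Let $A$ be a continuous factor. A subgroup $G\subset A^\times$ is \emph{replicable} if for every power $N$ of $2$ there are $v\in A^\times$ and matrix units $e_{st}\in A$ ($0\le s,t<N$) such that
\begin{itemize}
\item[a)] $\sum_te_{tt}=1$, and the $e_{st}$ commute with $v$ and with $G$;
\item[b)] the subgroups $v^{-i}Gv^i$ ($0\le i<N$) commute with one another.
\end{itemize}
We call $A$ \emph{approximately replicable} if for every finite $X\subset A^\times$ and every $\epsilon>0$ there is a replicable subgroup $G$ such that each element of $X$ is within distance $\epsilon$ of $G$.
\end{defi}

\begin{exas}\label{exas:rep}
\item[i)] Let $B=M_{2^d}\Bbbk\subset\cM_\Bbbk$. The inclusion extends to $B^{\otimes N}\otimes M_N\Bbbk\subset\cM_\Bbbk$, with $B$ as the first tensor factor. Let $v\in B^{\otimes N}$ permute the factors cyclically, and let $e_{st}$ be the matrix units of $M_N\Bbbk$. This shows that $B^\times$ is replicable. A unit of $\cM_\Bbbk$ and its inverse can be approximated by elements of such a $B$. By Lemma \ref{lem:units} applied to $B$, the unit can be approximated by elements of $B^\times$. Hence $\cM_\Bbbk$ is approximately replicable.

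\item[ii)] Write $R$ as the weak closure of $\bigcup_dM_{2^d}\C$. By Kaplansky's density theorem, any finite subset of $R^\omega$ lies in a subalgebra $B=\prod_\omega B_j$ with $B_j=M_{2^{d_j}}\C$. Using polar decompositions, we see that any finite subset of $\cU(R^\omega)^\times$ lies in $\cU(B)^\times$ for such a $B$. For each $j$ choose $v$ and $e_{st}$ as in i), and pass to their classes in $R^\omega$. Conditions a) and b) then hold with the algebra $B$ in place of $G$. Every element of $\cU(B)$ is a fraction of elements of $B$, so they also hold for $G=\cU(B)^\times$. Hence $\cU(R^\omega)$ is approximately replicable.
\end{exas}

\begin{lem}\label{lem:average}
Let $G\subset A^\times$ be replicable and let $N$ be a power of $2$. There are a homomorphism $\psi:G\to A^\times$, whose image commutes with $G$, and an element $u\in A^\times$, such that for all $g\in G$
\[
\rk(\psi(g)-1)\le N\rk(g-1),\qquad\rk\bigl(g\psi(g)-u\psi(g)u^{-1}\bigr)\le 1/N.
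\]
If $A=\cU(R)$ and $G=U(M_{2^d}\C)$, then $u$ and all $\psi(g)$ can be taken unitary, with
\[
\|\psi(g)-1\|_2\le N\|g-1\|_2,\qquad\|g\psi(g)-u\psi(g)u^{-1}\|_2\le2/\sqrt N.
\]
\end{lem}
\begin{proof}
Put $g^{(i)}=v^{-i}gv^i$ and $p_i=\sum_{t\ge i}e_{tt}$. Define
\[
\psi(g)=\sum_{t=0}^{N-1}g^{(1)}\cdots g^{(t)}e_{tt}=\prod_{i=1}^{N-1}\bigl(1+(g^{(i)}-1)p_i\bigr).
\]
By Definition \ref{defi:rep}, $\psi$ is a homomorphism and its image commutes with $G$. The product formula gives the first inequality.

Let $u=(\sum_te_{t-1,t})v$, with indices taken modulo $N$. Conjugation by $u$ sends $g^{(i)}$ to $g^{(i-1)}$ and $e_{tt}$ to $e_{t-1,t-1}$. Hence
\[
g\psi(g)-u\psi(g)u^{-1}=\bigl(g^{(0)}\cdots g^{(N-1)}-1\bigr)e_{N-1,N-1}.
\]
This gives the second inequality. In the unitary case, take $v$ and $e_{st}$ as in Example \ref{exas:rep} i). The same two formulas give the estimates in the $2$-norm.
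\end{proof}

The two estimates of the lemma pull $N$ in opposite directions. This is why we use the ideal $\ell^{0+}$, which is closed under square roots.

\begin{prop}\label{prop:binate}
\item[i)] If $A$ is approximately replicable, then $Q(A)^\times$ is binate.
\item[ii)] The group $U(R^\omega)$ is binate.
\end{prop}
\begin{proof}
i) Let $H\subset Q(A)^\times$ be finitely generated. By Lemma \ref{lem:units}, its generators lift to sequences of units. After changing the $j$-th terms by at most $2^{-j}$ in rank, we may assume that these lie in a replicable subgroup $G_j$. The lifts generate a countable group $\tilde H\subset\prod_jG_j$ which maps onto $H$.

Enumerate the kernel of $\tilde H\to H$ as $g^1,g^2,\dots$, and put $\epsilon^i_j=\rk(g^i_j-1)$. Each sequence $\epsilon^i$ lies in $\ell^{0+}$. Choose $c_i>0$ with $\sum_j(c_i\epsilon^i_j)^{1/i}\le2^{-i}$, and set
\[
\epsilon_j=\max\bigl(2^{-j},\ \sup_ic_i\epsilon^i_j\bigr)\in(0,1].
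\]
For $i\ge1/p$ we have $\sum_j(c_i\epsilon_j^i)^p\le2^{-i}$. It follows that $\epsilon\in\ell^{0+}$.

Let $N_j$ be the power of $2$ with $\epsilon_j^{-1/2}\le N_j<2\epsilon_j^{-1/2}$. Apply Lemma \ref{lem:average} to $G_j$ and $N_j$, obtaining $\psi_j$ and $u_j$. Then
\[
\rk(\psi_j(g^i_j)-1)\le2c_i^{-1}\epsilon_j^{1/2},\qquad 1/N_j\le\epsilon_j^{1/2},
\]
and $\epsilon^{1/2}\in\ell^{0+}$. By the first estimate, $\prod_j\psi_j$ descends to a homomorphism $\psi:H\to Q(A)^\times$. Its image commutes with $H$. By the second, \eqref{eq:binate} holds for the class $u$ of $(u_j)$.

ii) The generators of a finitely generated subgroup $H\subset U(R^\omega)$ lift to sequences of unitaries in algebras $M_{2^{d_j}}\C\subset R$. Define $\tilde H$ and $g^i$ as before, and put
\[
\epsilon_j=2^{-j}+\sum_{i\ge1}2^{-i-2}\|g^i_j-1\|_2\in(0,1].
\]
Then $\lim_\omega\epsilon_j=0$, and $\|g^i_j-1\|_2\le2^{i+2}\epsilon_j$. Choose $N_j$ as before and use the second half of Lemma \ref{lem:average}.
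\end{proof}

\section{Hochschild chains over free group factors}\label{sec:hh}

\subsection{A family of chains}
We write chains of the bar complex of a group as combinations of symbols $[s_1|\cdots|s_i]$, so that the boundary of $[s|t]$ is $[t]-[st]+[s]$. For a unital $\C$-algebra $B$, the Dennis trace is a homomorphism
\[
H_2(GL(B),\Z)\to HH_2(B)
\]
to Hochschild homology over $\C$ (\cite[\S8.4]{loday}). On chains of $B^\times$ it is given by
\[
D[s|t]=(st)^{-1}\otimes s\otimes t.
\]
We write $b$ for the Hochschild boundary.

Let $a_1,\dots,a_n$ be the generators of $\F_n$. Put $p_i=a_1\cdots a_i$ and $q_i=a_i\cdots a_1$, with $p_0=q_0=1$. The chain
\begin{equation}\label{eq:kappa}
\kappa_n=\sum_{i=2}^n\bigl([p_{i-1}|a_i]-[a_i|q_{i-1}]\bigr)
\end{equation}
has boundary $[q_n]-[p_n]$.

Let $M_r=M_r\C$, with normalized trace $\tr$ and norm $\|x\|_2^2=\tr(x^*x)$. Give $V=M_r^n$ the corresponding Hilbert norm. Suppose we are given the following data:
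\begin{itemize}
\item an algebra $\cF\supset\C[\F_n]$;
\item a unital homomorphism $\cF\to M_r$, $f\mapsto\bar f$, with each $\bar a_i$ unitary;
\item a linear map $\partial:\cF\to\operatorname{Hom}_\C(V,M_r)$ such that
\end{itemize}
\begin{equation}\label{eq:leibniz}
\partial(fg)(\xi)=\partial f(\xi)\bar g+\bar f\,\partial g(\xi),\qquad\partial a_i(\xi)=\xi_i.
\end{equation}
We then have a linear map $\Theta$ from $\cF^{\otimes3}$ to bilinear forms on $V$,
\[
\Theta(f_0\otimes f_1\otimes f_2)(\xi,\eta)=\tr\bigl(\bar f_0\,\partial f_1(\xi)\,\partial f_2(\eta)\bigr).
\]
The Leibniz rule and the trace property give $\Theta b=0$. The form associated with an elementary tensor factors through $M_r$, so it has rank at most $r^2$.

\begin{lem}\label{lem:nondeg}
If $n$ is even, all singular values of the form $\Theta(D\kappa_n)$ are at least $1/(4n)$.
\end{lem}
\begin{proof}
We omit the bars. Make the unitary changes of variables
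\[
X_j=p_{j-1}\xi_jp_j^{-1},\qquad Y_j=p_{j-1}\eta_jp_j^{-1}.
\]
Let $w_j=p_{j-1}a_jq_{j-1}$, and define a unitary operator $W$ on $V$ by $(WX)_j=w_j^{-1}X_jw_j$. Then $(WX)_j=q_j^{-1}\xi_jq_{j-1}$. By \eqref{eq:leibniz},
\[
\partial p_i(\xi)p_i^{-1}=\sum_{j\le i}X_j,\qquad q_i^{-1}\partial q_i(\eta)=\sum_{j\le i}(WY)_j .
\]
Therefore
\[
\Theta(D\kappa_n)(\xi,\eta)=\sum_{j<i}\tr(X_jY_i)-\sum_{j>i}\tr\bigl((WX)_j(WY)_i\bigr).
\]
Define $J,J'$ on $V$ by $(JX)_i=X_{i-1}$ and $J'=W^{-1}J^*W$, with the convention $X_0=X_{n+1}=0$. The pairing $\sum_i\tr(X_iY_i)$ is preserved by $W$. With respect to it, our form is represented by the operator
\[
(1-J)^{-1}J-J'(1-J')^{-1}=(1-J)^{-1}(J-J')(1-J')^{-1}.
\]
We have $((J-J')X)_i=X_{i-1}-W_i'X_{i+1}$, where each $W_i'$ is a unitary operator on $M_r$.

Consider the system $(J-J')X=Z$. The equations with odd $i$ determine $X_2,X_4,\dots,X_n$ in turn. Since $n$ is even, those with even $i$ determine $X_{n-1},X_{n-3},\dots,X_1$ in turn. Each block of $(J-J')^{-1}$ is thus zero or unitary, whence $\|(J-J')^{-1}\|\le n$. As $\|1-J\|$ and $\|1-J'\|$ are at most $2$, the lemma follows.
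\end{proof}

\subsection{A volume estimate}
Regard $M_r$ as a real Euclidean space with norm $|x|=r\|x\|_2$. For the induced metric, the classical formula for the volume of the unitary group gives
\begin{equation}\label{eq:vol}
\vol U(r)=r^{r^2/2}\,\frac{(2\pi)^{r(r+1)/2}}{1!\,2!\cdots(r-1)!}\ge1 .
\end{equation}
The essential point of the next lemma is that its constant does not depend on the coefficients of $P$.

\begin{lem}\label{lem:bezout}
Given $n,c,q,L\ge1$, there is a constant $C$ such that the following holds for every $r$. Let
\[
P:M_r^n\times\R^E\to\R^{E'},\qquad E'\le cr^2,
\]
be a real polynomial map of degree at most $q$, whose first $E$ coordinates are those of $y\in\R^E$. Assume that the set of those $a\in U(r)^n$ for which $|P(a,y)|\le Lr$ for some $y$ has Haar probability at least $1/2$.

Then there are a point $(a,y)\in U(r)^n\times\R^E$ with $|P(a,y)|\le(L+1)r$, and a real linear map $T:T_aU(r)^n\to\R^E$, such that for every $K>1$ the map
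\[
\xi\mapsto dP_{(a,y)}(\xi,T\xi)
\]
has at most $Cr^2/\log K$ singular values larger than $K$.
\end{lem}
\begin{proof}
Put $d=nr^2$. By Sard's theorem, the map $\nabla_y|P|^2:U(r)^n\times\R^E\to\R^E$ has a regular value $\beta$ with $|\beta|\le1$. Its preimage $Z$ is a closed submanifold of dimension $d$. Embed $Z$ in $\R^{2d+E'}$ by $(a,y)\mapsto(a,P(a,y))$, and give it the induced metric. Let $Z_0\subset Z$ be the compact subset where $|P|\le(L+1)r$.

Let $a$ be as in the hypothesis. Since $|y|\le|P(a,y)|$, the function $y\mapsto|P(a,y)|^2-\langle\beta,y\rangle$ has a minimum. At a minimum point we have $(a,y)\in Z$ and
\[
|P|^2-|P|\le L^2r^2+Lr,
\]
so $|P|\le Lr+1$. By \eqref{eq:vol}, the image of the projection $\pi:Z_0\to U(r)^n$ therefore has volume at least $1/2$.

Next we bound $\vol Z_0$ from above. Let $\pi_F:Z\to\R^d$ be the projection to a set $F$ of $d$ coordinates. The squares of the Jacobians of the $\pi_F$ add up to $1$, so their absolute values add up to at least $1$. The preimages of a regular value of $\pi_F$ are nondegenerate solutions of $2d+E$ real polynomial equations in $2d+E$ unknowns: $d$ equations for unitarity, $E$ for $\nabla_y|P|^2=\beta$, and $d$ for $\pi_F$. All have degree at most $2q$. By B\'ezout's theorem there are at most $(2q)^{2d+E}$ such solutions.

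Moreover $\pi_F(Z_0)$ lies in the ball of radius $\rho r$ in $\R^d$, where $\rho=\sqrt n+L+1$. This ball has volume at most $(2\pi e\rho^2r^2/d)^{d/2}\le(5\rho)^d$. The area formula now gives
\[
\vol Z_0\le2^{2d+E'}(2q)^{2d+E}(5\rho)^d\le C_0^{r^2},
\]
where $C_0$ depends only on $n,c,q,L$.

By the area formula again, the Jacobian of $\pi$ is at least $\frac12C_0^{-r^2}$ at some point of $Z_0$. At that point the tangent space of $Z\subset U(r)^n\times\R^E$ is the graph of a linear map $T$. The Jacobian of $\pi$ equals $\prod_i(1+s_i^2)^{-1/2}$, where the $s_i$ are the singular values of $\xi\mapsto dP(\xi,T\xi)$. So we may take $C=\log(2C_0)$.
\end{proof}

\subsection{Chains which do not bound}

\begin{prop}\label{prop:nobound}
Let $n$ be even, $2\le n\le m\le\infty$, and $M=L\F_m$. Regard $\F_n$ as the subgroup generated by the first $n$ generators of $\F_m$. If $\theta\in\cU(M)^{\otimes3}$ is a sum of at most $n-2$ elementary tensors, then $D\kappa_n+\theta$ is not a Hochschild boundary.
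\end{prop}
\begin{proof}
Suppose that $D\kappa_n+\theta=bw$.

\emph{Step 1: lifting to a free algebra.}
Let $\cF$ be the free product of the unital algebras $\C[\F_n]$ and $\C\langle Y_1,\dots,Y_e\rangle$. For suitable $e$ there is a homomorphism $\cF\to\cU(M)$, extending the inclusion of $\C[\F_n]$, along which $w$ and the elementary tensors of $\theta$ lift. Let $\mathfrak a$ be its kernel, and $\tilde w$, $\tilde\theta$ the lifts. Then
\begin{equation}\label{eq:lift}
D\kappa_n+\tilde\theta=b\tilde w+\sum_{i=1}^lf^i_0\otimes f^i_1\otimes f^i_2,
\end{equation}
where in the $i$-th summand one of the three entries, call it $F_i$, belongs to $\mathfrak a$. We call the remaining $2l$ entries \emph{ordinary}. We may assume $l\ge1$. Put $\delta=1/(5l)$.

Since $M$ is dense in $\cU(M)$ for the rank metric, we can replace the images of the $Y_j$ by elements $y'_j\in M$ so that
\[
\rk F_i(a,y')\le\delta/2\qquad(1\le i\le l).
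\]
Let $L_0\ge1$ bound the operator norms of the $y_j$, of the $F_i(a,y)$, and of the ordinary entries $f(a,y)$, for all $y\in M^e$ with $\|y_j\|\le\|y'_j\|$.

\emph{Step 2: matrix models.}
Let $0<\gamma<1$; its value will be fixed at the end. By Kaplansky's density theorem there are $y_j''\in\C[\F_m]$ with $\|y''_j\|\le\|y_j'\|$ and
\[
\|F_i(a,y'')-F_i(a,y')\|_2^2<\gamma^2\delta/2 .
\]
Let $g$ be the spectral projection of $|F_i(a,y'')|$ for $[\gamma,\infty)$, and let $g'$ be its meet with the kernel projection of $F_i(a,y')$. Then $\gamma^2\tau(g')<\gamma^2\delta/2$ and $\tau(g')\ge\tau(g)-\delta/2$. Hence $\tau(g)<\delta$.

Now replace the finitely many generators of $\F_m$ that occur by independent Haar distributed elements of $U(r)$. By asymptotic freeness (\cite{voi91}), the normalized trace of each word converges in probability to its trace in $M$. The operator norms of our finitely many elements stay bounded, so the distributions of their singular values converge weakly in probability. Thus for large $r$, with probability at least $1/2$, the following hold:
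\begin{itemize}
\item the matrices $y_j''$, $F_i$, and the ordinary entries have $2$-norm at most $2L_0$;
\item each $F_i$ has at most $\delta r$ singular values $\ge\gamma$.
\end{itemize}
Fix a projection $p\in M_r$ of rank $\lfloor\delta r\rfloor$. By the second property, there is a unitary $u_i$ such that $\|F_i-u_ipv_i\|\le\gamma$, where $v_i=u_i^*F_i$.

Let $y=(y_1,\dots,y_e,u_1,v_1,\dots,u_l,v_l)$ now range over $M_r^{e+2l}$. Define
\[
P(a,y)=\Bigl(y,\ \bigl(f(a,y)\bigr)_{f\text{ ordinary}},\ \bigl(\gamma^{-1}(F_i(a,y)-u_ipv_i)\bigr)_{i}\Bigr),
\]
where $a_i^{-1}$ is read as $a_i^*$. This is a real polynomial map with $e+5l$ matrix components. Its degree is bounded independently of $\gamma$ and $r$. By the above and Fubini's theorem, for large $r$ it satisfies the hypothesis of Lemma \ref{lem:bezout} with $L=2L_0\sqrt{e+5l}$.

The constant $C$ of that lemma is thus independent of $\gamma$ and $r$. Choose $K>1$ with $C/\log K\le\delta$. Let $(a,y)$ and $T$ be as in the conclusion of the lemma.

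\emph{Step 3: estimating the forms.}
Evaluation at $(a,y)$ is a homomorphism $\cF\to M_r$. The space $V=M_r^n$ is the complexification of $T_aU(r)^n$. Let $\partial f$ be the complex linear extension of $\xi\mapsto df_{(a,y)}(\xi,T\xi)$. Then \eqref{eq:leibniz} holds, and so $\Theta$ is defined.

Say that a linear map or a bilinear form has \emph{type} $(t,\nu)$ if it is the sum of one of norm at most $t$ and one of rank at most $\nu r^2$. By Lemma \ref{lem:bezout}, the complexified derivative of each component of $P$ has type $(2K,\delta)$.

Each component of $P(a,y)$ has $2$-norm at most $L+1$. It therefore has at most $\delta r$ singular values larger than $K'=(L+1)/\sqrt\delta$. So left multiplication by it on $M_r$ has type $(K',\delta)$.

Finally, multiplication by $u_ipv_i$ has rank at most $\delta r^2$. The derivative of $u_ipv_i$ takes values in $M_rpv_i+u_ipM_r$, which has dimension at most $2\delta r^2$. Altogether we obtain these types:
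\[
\begin{array}{l|cc}
&\text{multiplication by }\bar f&\partial f\\ \hline
f\text{ ordinary}&(K',\delta)&(2K,\delta)\\
f=F_i&(\gamma K',2\delta)&(2\gamma K,3\delta)
\end{array}
\]
Hence each $\Theta(f_0^i\otimes f_1^i\otimes f_2^i)$ has type $(4\gamma K^2K',5\delta)$.

Apply $\Theta$ to \eqref{eq:lift}. We have $\Theta b=0$, the rank of $\Theta(\tilde\theta)$ is at most $(n-2)r^2$, and $5l\delta=1$. So $\Theta(D\kappa_n)$ has type
\[
(4l\gamma K^2K',\ n-1).
\]
The numbers $l$, $K$ and $K'$ do not depend on $\gamma$. We may therefore choose $\gamma$ with $4l\gamma K^2K'<1/(4n)$, and then take $r$ large. Since $\dim V=nr^2$, the form $\Theta(D\kappa_n)$ then has a singular value smaller than $1/(4n)$. This contradicts Lemma \ref{lem:nondeg}.
\end{proof}

\section{$K$-theory}\label{sec:K}

\subsection{Vanishing}

\begin{thm}\label{thm:vanish}
\item[i)] Let $A$ be an approximately replicable continuous factor with $M_2A\cong A$. Then $K_n(A)=0$ for all $n\ge1$, and $A^\times$ is acyclic. This applies to $\cM_\Bbbk$ for every field $\Bbbk$, and to $\cU(R^\omega)$.
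\item[ii)] The group $U(R^\omega)$ is acyclic.
\end{thm}
\begin{proof}
A continuous factor has a unique rank function (\cite{good}), so the isomorphism $M_2A\cong A$ preserves normalized ranks. For each $t$ we thus have
\[
GL_{2^t}(Q(A))=Q(M_{2^t}A)^\times\cong Q(A)^\times .
\]
This group is binate by Proposition \ref{prop:binate}, hence acyclic. So $GL(Q(A))$ is acyclic, and $BGL(Q(A))^+$ is contractible. Thus $K_n(Q(A))=0$ for all $n\ge1$. By Theorem \ref{thm:descent}, $K_n(A)=0$ for all $n\ge1$.

It follows that $GL(A)$ is acyclic. Since $A$ has stable rank one, van der Kallen's stability theorem (\cite{vdk}) shows that for each $i$, the map $H_i(GL_m(A),\Z)\to H_i(GL(A),\Z)$ is bijective when $m$ is large. As $A^\times\cong GL_{2^t}(A)$ for every $t$, the group $A^\times$ is acyclic.

The rings $\cM_\Bbbk$ and $\cU(R^\omega)$ are approximately replicable by Examples \ref{exas:rep}. Each is isomorphic to its ring of $2\times2$ matrices: this is clear for $\cM_\Bbbk$, and follows from $M_2R\cong R$ for $\cU(R^\omega)$. Part ii) follows from Proposition \ref{prop:binate} ii).
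\end{proof}

\subsection{Nonvanishing}
Let $M$ be a $\mathrm{II}_1$ factor. By Broise's theorem (\cite{broise}) the group $U(M)$ is perfect. It therefore lies in the commutator subgroup $E(M)$ of $GL(M)$, and the inclusion induces a map
\[
H_2(U(M),\Z)\to H_2(E(M),\Z)=K_2(M).
\]

\begin{thm}\label{thm:free}
Let $2\le m\le\infty$ and $M=L\F_m$. The image of $H_2(U(M),\Z)$ in $K_2(\cU(M))$ has infinite rank.
\end{thm}
\begin{proof}
Since $U(L\F_2)$ is perfect, there is a $2$-chain of this group whose boundary is $[a_1]$. Let $\lambda$ be the number of its terms.

Let $2\le n\le m$ be finite. Each of the pairs $(p_n,a_1)$ and $(q_n,a_1)$ freely generates a subgroup of $\F_m$, and so defines an embedding $L\F_2\to M$. Transporting our chain along these embeddings, we find that each of $[p_n]$ and $[q_n]$ is the boundary of a chain of $U(M)$ with $\lambda$ terms. By \eqref{eq:kappa}, there is a cycle
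\[
z_n=\kappa_n+\theta_n
\]
of $U(M)$ in which $\theta_n$ has at most $2\lambda$ terms. In all, $z_n$ has at most $2n+2\lambda$ terms.

Choose even integers $n_1<n_2<\cdots$ such that
\[
n_j-2\ge2\lambda+\sum_{i<j}(2n_i+2\lambda).
\]
Fix $l$, and suppose first that $m\ge n_l$. A nontrivial complex linear combination of $Dz_{n_1},\dots,Dz_{n_l}$ can be rescaled to the form $D\kappa_{n_j}+\theta$, where $\theta$ is a sum of at most $n_j-2$ elementary tensors. By Proposition \ref{prop:nobound} it is not a boundary. So the classes of these $l$ cycles are linearly independent in $HH_2(\cU(M))$. The Dennis trace of $H_2(U(M),\Z)$ factors through $K_2(\cU(M))$. Hence the image in the statement has rank at least $l$.

If $m<n_l$, we use Voiculescu's isomorphism (\cite{voi90})
\[
M\cong M_d(M'),\qquad M'=L\F_{1+d^2(m-1)},
\]
with $d$ so large that the previous paragraph applies to $M'$. The inclusion $U(M')\to U(M)$, $u\mapsto u\oplus1$, is compatible with the Morita isomorphism $K_2(\cU(M'))\cong K_2(\cU(M))$. So the rank is again at least $l$. Since $l$ was arbitrary, the proof is complete.
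\end{proof}

The Dennis trace of $H_2(U(M),\Z)$ also factors through $H_2(\cU(M)^\times,\Z)$. This gives the last assertion of Theorem \ref{intro:free}.

\begin{thebibliography}{99}

\bibitem{ac} B. Abadie and G. Corti\~nas, \emph{Homotopy invariance through small stabilizations}, arXiv:1212.5901.

\bibitem{aas} P. Antonini, S. Azzali and G. Skandalis, \emph{Flat bundles, von Neumann algebras and $K$-theory with $\R/\Z$-coefficients}, J. K-Theory \textbf{13} (2014), 275--303.

\bibitem{bs} J. Bernard and F. M. Schneider, \emph{Algebraic properties of unit groups of continuous rings}, preprint.

\bibitem{ber} A. J. Berrick, \emph{Universal groups, binate groups and acyclicity}, Group theory (Singapore, 1987), de Gruyter, Berlin, 1989, 253--266.

\bibitem{broise} M. Broise, \emph{Commutateurs dans le groupe unitaire d'un facteur}, J. Math. Pures Appl. \textbf{46} (1967), 299--312.

\bibitem{bip} D. Burago, S. Ivanov and L. Polterovich, \emph{Conjugation-invariant norms on groups of geometric origin}, Adv. Stud. Pure Math. \textbf{52} (2008), 221--250.

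\bibitem{cp} G. Corti\~nas and N. C. Phillips, \emph{Algebraic $K$-theory and properly infinite $C^*$-algebras}, arXiv:1402.3197.

\bibitem{cmr} J. Cuntz, R. Meyer and J. Rosenberg, \emph{Topological and bivariant $K$-theory}, Oberwolfach Seminars 36, Birkh\"auser, Basel, 2007.

\bibitem{fh} T. Fack and P. de la Harpe, \emph{Sommes de commutateurs dans les alg\`ebres de von Neumann finies continues}, Ann. Inst. Fourier \textbf{30} (1980), 49--73.

\bibitem{gol} W. M. Goldman, \emph{The symplectic nature of fundamental groups of surfaces}, Adv. Math. \textbf{54} (1984), 200--225.

\bibitem{good} K. R. Goodearl, \emph{Von Neumann regular rings}, second edition, Krieger, Malabar, 1991.

\bibitem{hm} P. de la Harpe and D. McDuff, \emph{Acyclic groups of automorphisms}, Comment. Math. Helv. \textbf{58} (1983), 48--71.

\bibitem{hjk} B. Hayes, D. Jekel and S. Kunnawalkam Elayavalli, \emph{Vanishing first cohomology and strong $1$-boundedness for von Neumann algebras}, preprint, 2021.

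\bibitem{vdk} W. van der Kallen, \emph{Homology stability for linear groups}, Invent. Math. \textbf{60} (1980), 269--295.

\bibitem{loday} J.-L. Loday, \emph{Cyclic homology}, second edition, Springer, Berlin, 1998.

\bibitem{luck} W. L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, Berlin, 2002.

\bibitem{lr} W. L\"uck and M. R{\o}rdam, \emph{Algebraic $K$-theory of von Neumann algebras}, K-Theory \textbf{7} (1993), 517--536.

\bibitem{vn} J. von Neumann, \emph{Continuous geometry}, Princeton University Press, 1960.

\bibitem{sus} A. A. Suslin, \emph{Excision in integer algebraic $K$-theory}, Proc. Steklov Inst. Math. \textbf{208} (1995), 255--279.

\bibitem{sw} A. A. Suslin and M. Wodzicki, \emph{Excision in algebraic $K$-theory}, Ann. of Math. (2) \textbf{136} (1992), 51--122.

\bibitem{var} K. Varadarajan, \emph{Pseudo-mitotic groups}, J. Pure Appl. Algebra \textbf{37} (1985), 205--213.

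\bibitem{voi90} D. Voiculescu, \emph{Circular and semicircular systems and free product factors}, Progr. Math. 92, Birkh\"auser, Boston, 1990, 45--60.

\bibitem{voi91} D. Voiculescu, \emph{Limit laws for random matrices and free products}, Invent. Math. \textbf{104} (1991), 201--220.

\bibitem{yc} Y. Yomdin and G. Comte, \emph{Tame geometry with application in smooth analysis}, Lecture Notes in Math. 1834, Springer, Berlin, 2004.

\end{thebibliography}

\end{document}
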